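\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Le}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}

\newcommand{\ra}{\rightarrow}
\newcommand{\ol}{\overline}
\newcommand{\E}{\mathbb E}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Core}{\operatorname{Core}}
\newcommand{\Link}{\operatorname{Link}}

\begin{document}

\title{Rapid Decay for Groups Acting on $CAT(0)$ 2-complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 \emph{Mathematics Subject Classification.} Primary 20F67, 20F65;
Secondary 43A15, 57K20.}
\thanks{\emph{Key words and phrases.} Rapid decay, $CAT(0)$, 2-complex,
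property A, flat triangle, barycenter.}

\begin{abstract}
We prove that every group acting properly and cocompactly on a $CAT(0)$
$2$-complex has the rapid decay property. More generally, this holds for
groups acting with stabilizers of bounded order on a finite product of
$CAT(0)$ $2$-complexes with finitely many shapes. No condition is imposed on
the angles of the cells. The main geometric step is to show that such
complexes have property A with linear control.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the rapid decay property for groups acting on
$CAT(0)$ $2$-complexes. By a \emph{$CAT(0)$ $2$-complex} we mean a simplicial
complex of dimension at most $2$, built from Euclidean simplices of finitely
many isometry types, whose path metric is $CAT(0)$. The complex need not be
locally finite or geodesically complete.

Let $\Gamma$ be a group with a length function $\ell$, and $\lambda$ its left
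regular representation. The group has the \emph{rapid decay property}
(property RD) with respect to $\ell$ if there are constants $C, D$ such that
$$\|\lambda(\psi)\|\le C(1+r)^D\|\psi\|_2$$
for every $r\ge 0$ and every finitely supported function $\psi$ on $\Gamma$
that vanishes outside $\{\ell\le r\}$. If $\Gamma$ is finitely generated and
this holds for some $\ell$, then it holds for the word length, and one simply
says that $\Gamma$ has property RD. The property controls the return
probabilities of random walks (I. Chatterji, C. Pittet and L. Saloff-Coste
\cite{CPS}), and it is a main ingredient in V. Lafforgue's work on the
Baum--Connes conjecture \cite{L2}.

Whether all $CAT(0)$ groups have property RD is a well-known problem; see the
list of open cases in I. Chatterji's survey \cite{C}. It has remained open
even in dimension $2$. Property RD is known for free groups (U. Haagerup
\cite{Ha}), for hyperbolic groups (P. Jolissaint \cite{J}, P. de la Harpe
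\cite{dH}), for groups hyperbolic relative to subgroups with property RD
(C. Dru\c tu and M. Sapir \cite{DS}), and for groups acting geometrically on
$CAT(0)$ cube complexes (I. Chatterji and K. Ruane \cite{CR}). The results
closest to ours concern $2$-complexes with special cells. J. Ramagge,
G. Robertson and T. Steger \cite{RRS} treated buildings of types
$\tilde A_1\times\tilde A_1$ and $\tilde A_2$ (see also V. Lafforgue
\cite{L1}, and the recent proof of A. Boyer and T. Nguyen \cite{BN}), and
S. Barr\'e and M. Pichot \cite{BP} treated complexes of equilateral triangles.
The method of \cite{RRS} reduces arbitrary triangles to flat equilateral ones.
It runs into difficulties already for the remaining $2$-dimensional buildings
(M. Talbi \cite{T}; see the discussion in \cite{C}). We solve the problem for
all $2$-complexes, and for their products.

\vspace{3mm}

\noindent
{\bf Theorem \ref{main}.}
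\emph{Let $X$ be a product of finitely many $CAT(0)$ $2$-complexes, $o\in X$,
and $\Gamma$ a group acting on $X$ by isometries. Suppose that either the
action is proper and cocompact, or the action is cellular and the vertex
stabilizers have uniformly bounded order. Then $\Gamma$ has property RD with
respect to $\ell(\gamma)=d(o,\gamma o)$.}

\vspace{3mm}

In particular the fundamental group of any compact nonpositively curved
piecewise Euclidean $2$-complex has property RD (Corollary \ref{compact}).

The theorem is obtained from two results of different nature. The first is
geometric. Property A of G. Yu \cite{Y} asks for probability measures $\mu_p$,
supported near $p$, which vary slowly with $p$. We say that a space has
\emph{linear property A} if measures that vary slowly at scale $r$ can be
supported in balls of radius proportional to $r$ (Definition \ref{linA}).

\vspace{3mm}

\noindent
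{\bf Theorem \ref{thA}.}
\emph{Every $CAT(0)$ $2$-complex has linear property A.}

\vspace{3mm}

Linear property A is a probabilistic weakening of finite Assouad--Nagata
dimension. That dimension is finite for Euclidean buildings (U. Lang and
T. Schlichenmaier \cite{LS}). M. Blufstein, V. Chepoi, H. Gui and D. Osajda
\cite[Question 5.1]{BCGO} ask whether it is finite, at large scales, for all
cocompact $CAT(0)$ $2$-complexes. We do not answer that question, but the
weaker property is enough here because of the second result.

\vspace{3mm}

\noindent
{\bf Theorem \ref{thB}.}
\emph{Let $X$ be a complete $CAT(0)$ space with linear property A, $o\in X$,
and $\Gamma$ a group with a uniformly discrete isometric action on $X$. Then
$\Gamma$ has property RD with respect to $\ell(\gamma)=d(o,\gamma o)$.}

\vspace{3mm}

Our starting point for Theorem \ref{thA} is an idea of X. Xie \cite{X}. To
show that segments in the Tits boundary of a $2$-complex bound flat sectors
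away from their endpoints, he looks at such a segment from a point where its
visual angle is almost its length. The resulting ideal triangle is filled by a
surface, its support set, and the Gauss--Bonnet formula leaves little room for
curvature. Since there are only finitely many shapes, curvature cannot occur
in small amounts, and the surface is exactly flat. We apply this idea to
finite triangles with two vertices on a metric sphere and the third at its
center, with a reduced disc diagram in the role of the support set.

Here is how the flat triangles are used. The radial projection of a distant
ball to a sphere is a tree. Its branch points lie on nearly radial edges of
the complex. If the angles of the cells are not rational multiples of $\pi$,
two such edges can be almost parallel without being parallel, and the center
of the sphere does not orient the tree. We single out at most two germs at
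each branch point by following its edge toward the center. In a flat triangle
two edge paths cannot cross at a very small angle, and this forces the chosen
germs to fit together. They determine a canonical arc in the tree. Moving
points randomly toward the ends of this arc halves their distance with high
probability, and iteration gives Theorem \ref{thA}.

For Theorem \ref{thB} we localize a convolution operator to a ball and form
the reversible Markov chain of its top eigenvector. The barycenters of
consecutive blocks of the chain are close to one another, for a suitable
bounded block length. They allow us to replace the operator by one of half the
range, at the cost of a constant factor.

Section \ref{prelim} fixes notation and collects standard facts. Theorem
\ref{thA} is proved in Section \ref{secA}. Section \ref{secB} contains the
proofs of Theorems \ref{thB} and \ref{main}; it uses only the statement of
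Theorem \ref{thA}.

\section{Preliminaries}\label{prelim}

General references for this section are \cite{BH} and \cite{St}.

\subsection{$CAT(0)$ Spaces}\label{cat0}

Let $X$ be a complete $CAT(0)$ space. We write $pq$ for the geodesic segment
from $p$ to $q$, and $\ol B(p,r)$ for a closed ball. Each angle of a triangle
is at most the corresponding Euclidean comparison angle, so the three angles
add up to at most $\pi$. The nearest point projection $z\mapsto\bar z$ onto a
closed convex set $Y$ is $1$-Lipschitz, and $\angle_{\bar z}(z,y)\ge\pi/2$ for
$z\notin Y$ and $y\in Y-\{\bar z\}$.

Let $\mu$ be a finitely supported probability measure on $X$. The function
$y\mapsto\int d(y,z)^2d\mu(z)$ has a unique minimum point $b(\mu)$, the
\emph{barycenter} of $\mu$. Denote the minimum value by $\Var(\mu)$. The
variance inequality (K.-T. Sturm \cite{St}) states that
\begin{equation}\label{variance}
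\int d(y,z)^2\,d\mu(z)\ge \Var(\mu)+d(y,b(\mu))^2\qquad\text{for all } y\in X.
\end{equation}

\subsection{$CAT(0)$ $2$-Complexes}\label{complexes}

Let $X$ be a $CAT(0)$ $2$-complex. It is complete, and it is proper if it is
locally finite. The triangles containing an edge $e$ are the \emph{pages} of
$e$. For $y\in X$ the link $\Link(X,y)$ is a metric graph. We denote its path
metric by $d_y$; the angle between two directions is the minimum of $\pi$ and
their distance. If $y$ is interior to a triangle, the link is a circle of
length $2\pi$. If $y$ is interior to an edge $e$, it consists of the two
directions of $e$, joined by one arc of length $\pi$ for each page. If $y$ is
a vertex, the vertices and edges of the link correspond to the edges and
triangles of $X$ containing $y$.

A path in a link is \emph{reduced} if it is locally injective. A link has no
simple loop of length less than $2\pi$. This has the following consequences,
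which we use freely.

\noindent
(L1) A reduced path of length at most $\pi$ is a shortest path. The angle
between the endpoints of a reduced path of length $l$ is at least
$\pi-|\pi-l|$.

\noindent
(L2) Two reduced paths of length less than $\pi$ with the same endpoints
coincide.

Only finitely many numbers occur as angles of triangles of $X$, so the finite
sums of these angles form a closed discrete subset of $[0,\infty)$. We fix
$\delta\in(0,1)$ with the following property.

\noindent
(G) If a finite sum of angles of triangles of $X$ differs by less than
$\delta$ from one of the numbers $0,\pi,2\pi$, then it equals that number.

\noindent
In particular every such angle is at least $\delta$. Throughout we set
$\eta=\delta/10$.

\subsection{Linear Property A}

The \emph{overlap} of two finitely supported probability measures is
$\ov(\mu,\nu)=\sum_z\min\{\mu(z),\nu(z)\}$. It is the largest probability with
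which random points of laws $\mu$ and $\nu$ can be made to coincide. Clearly
\begin{equation}\label{affinity}
\sum_z\sqrt{\mu(z)\nu(z)}\ge\ov(\mu,\nu).
\end{equation}

\begin{Def}\label{linA}
A metric space $X$ has \emph{linear property A} if for every $\epsilon>0$
there is a constant $C$ with the following property. For every $r>0$ and every
finite set $W\subset X$ there are finitely supported probability measures
$\mu_p$ ($p\in W$) on $X$ such that:\newline
(i) $\supp\mu_p\subset\ol B(p,Cr)$;\newline
(ii) $\ov(\mu_p,\mu_{p'})\ge 1-\epsilon$ whenever $d(p,p')\le r$.
\end{Def}

By taking product measures one sees that linear property A passes to finite
products.

\section{Linear Property A for $2$-Complexes}\label{secA}

This section is devoted to the following theorem.

\begin{Th}\label{thA}
Every $CAT(0)$ $2$-complex has linear property A.
\end{Th}

\subsection{Reduction}

We first show that it suffices to bring nearby points closer together, rather
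than to make them coincide.

\begin{Prop}\label{halving}
Let $X$ be a locally finite $CAT(0)$ $2$-complex. There is a constant $C_0$,
depending only on $\delta$, such that for every $r>0$ and every integer
$N\ge 100$ there are finitely supported probability measures $\kappa_p$
$(p\in X)$ with the following properties:\newline
\emph{(i)} $\supp\kappa_p\subset\ol B(p,C_0N^2r)$;\newline
\emph{(ii)} if $d(p,p')\le r$, then random points of laws $\kappa_p$ and
$\kappa_{p'}$ can be coupled so that their distance is at most $r/2$ with
probability at least $1-23/N$.
\end{Prop}

\begin{Le}\label{reduce}
Proposition \ref{halving} implies Theorem \ref{thA}.
\end{Le}

\begin{proof}
Let $0<\epsilon<1$ and $r>0$. Assume first that $X$ is locally finite. For
$j\ge0$ set $r_j=2^{-j}r$ and $N_j=\lceil 100(j+1)^2/\epsilon\rceil$. Starting
from $p_0=p$, choose $p_{j+1}$ at random according to the measure
$\kappa_{p_j}$ with parameters $r_j,N_j$. For every $J$ we have
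$d(p,p_J)\le C_1r$, where $C_1=C_0\sum_jN_j^22^{-j}<\infty$. Since
$\sum_j23/N_j<\epsilon/2$, the processes starting from two points with
$d(p,p')\le r$ can be coupled so that $d(p_J,p'_J)\le 2^{-J}r$ with
probability at least $1-\epsilon/2$.

Take an iterated barycentric subdivision of $X$ whose simplices have diameter
at most $r$. Barycentric coordinates assign to each point a probability
measure on the vertices of its simplex. As there are finitely many shapes,
this assignment is Lipschitz for the $\ell^1$ norm. Move $p_J$ to a random
vertex according to this measure, and let $\mu_p$ be the law of the result.
For large $J$ the measures $\mu_p$ satisfy Definition \ref{linA} with
$C=C_1+1$. This constant depends only on $\delta$ and $\epsilon$.

Now let $X$ be arbitrary and $W\subset X$ finite. Choose a finite connected
subcomplex $Y$ that contains all segments between points of $W$, and in which
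all triangles with vertices in $W$ are null-homotopic. The universal cover
$\tilde Y$ is a locally finite $CAT(0)$ $2$-complex by the link condition, and
it satisfies (G) with the same $\delta$. The complete graph on $W$ formed by
the segments lifts to $\tilde Y$, so the points of $W$ have lifts with
$d(\tilde p,\tilde p')\le d(p,p')$. The images of the measures
$\mu_{\tilde p}$ under the $1$-Lipschitz map $\tilde Y\ra X$ have the required
properties.
\end{proof}

For the rest of Section \ref{secA} we assume that $X$ is locally finite. We
fix a vertex $x$ and write $f(y)=d(x,y)$. For $y\ne x$ we let
$u_y\in\Link(X,y)$ be the direction of $yx$. The derivative of $f$ in a
direction $\xi$ at $y$ is $-\cos\angle(u_y,\xi)$.

\subsection{Trunks, Old Pages and Free Pages}

An edge is \emph{radial} if it lies on a geodesic issuing from $x$.

\begin{Le}\label{trunk}
Each non-radial edge $e$ has a page, called its \emph{trunk}, with the
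following property. If $y\in e$ and $\xi$ is a direction of $e$ at $y$, then
$0<d_y(\xi,u_y)<\pi$, and the shortest path from $\xi$ to $u_y$ starts in the
trunk. If $e$ is radial and $y\neq x$, then $d_y(\xi,u_y)$ is either $0$ or at
least $\pi$.
\end{Le}

\begin{proof}
The last statement is clear. A geodesic that runs along part of an edge cannot
leave it at an interior point, and $x$ is a vertex. Hence $e$ is radial as
soon as $\angle(\xi,u_y)\in\{0,\pi\}$ for one pair $(y,\xi)$.

Let $e$ be non-radial; then $x\notin e$. For $y$ interior to $e$ the segment
$yx$ starts in the interior of a page. This page is locally constant, hence
constant, because geodesics depend continuously on their endpoints. We call it
the trunk. Let $v$ be an endpoint of $e$. A small ball about $v$ is isometric
to a ball in the Euclidean cone over $\Link(X,v)$. Fix a point $x_0\ne v$ of
$vx$ inside this ball. For $y\in e$ close to $v$, the segment $yx$ passes
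through a point $x_1$ close to $x_0$. The segment $yx_1$ of the cone lies over
the shortest path in the link from $\xi$ to the direction of $x_1$. This path
starts in the same page as the shortest path from $\xi$ to $u_v$, so that page
is the trunk.
\end{proof}

Radial edges have no trunk. Let $v\ne x$ be an endpoint of an edge $e$. A
\emph{return} for $(e,v)$ is a reduced path of length $\pi$ in $\Link(X,v)$
which starts at the direction of $e$, begins in a page that is not the trunk
of $e$, and ends within distance $3\eta$ of $u_v$.

\begin{Def}\label{old}
A page $S$ of $e$ is \emph{old} for $(e,v)$ if $v\neq x$ and some return
beginning in $S$ satisfies one of the following conditions:\newline
(a) it does not end at a vertex of the link;\newline
(b) it ends at the direction of an edge $e'=vv'$ with $f(v')<f(v)$, and its
last page is old for $(e',v')$.\newline
A page of $e$ is \emph{free} for $(e,v)$ if it is neither old nor the trunk.
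\end{Def}

This is a definition by recursion on $f(v)$, which is legitimate since balls
contain finitely many vertices. Informally, one continues $e$ straight toward
$x$ inside the $1$-skeleton. A page is old if it can be carried along this
line up to a point where the line stops, and then wraps flatly around its end.

\begin{Le}\label{two}
At most two pages of $e$ are not free for $(e,v)$.
\end{Le}

\begin{proof}
We show by induction on $f(v)$ that there are at most two old pages, and at
most one if $e$ is not radial. We may assume that $v\ne x$ and that a return
exists.

Suppose some return ends at a point $m$ in the interior of an edge $I$ of the
link. Shortening or prolonging the return to an end of $I$ produces a path
whose length is a sum of angles. By (G), $m$ has distance at least $\delta$
from both ends of $I$. So $u_v$ and the endpoints of all returns lie in the
interior of $I$. Each return enters $I$ through one of its two ends. By (L2),
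two returns entering through the same end begin in the same page. Hence there
are at most two old pages. If $e$ is not radial, the shortest path from the
direction of $e$ to $u_v$ has length less than $\pi$ and begins in the trunk.
By (L2) no return enters $I$ through the same end as this path, so there is at
most one old page.

Otherwise all returns end at vertices of the link. As $6\eta<\delta$, they all
end at the direction of a single edge $e'=vv'$. By (L2) distinct returns have
distinct last pages. So either there are no old pages, or $f(v')<f(v)$ and the
old pages for $(e,v)$ inject into those for $(e',v')$. If $e'$ is radial, its
direction is $u_v$, and then $e$ is radial by (L1) and Lemma \ref{trunk}. The
claim now follows from the induction hypothesis.
\end{proof}

Let $q$ be an interior point of an edge $e$. The \emph{tilt} of $q$ is the
distance in $\Link(X,q)$ from $u_q$ to the nearer of the two directions of
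$e$. We call $q$ \emph{shallow} if its tilt is at most $\eta$. In this case
the nearer direction points to an endpoint $v$ of $e$, and a page is called
\emph{free at $q$} if it is free for $(e,v)$.

\subsection{Flat Triangles}\label{flat}

In this subsection $q_1\ne q_2$ are points with
\begin{equation}\label{thin}
f(q_1)=f(q_2),\qquad \angle_{q_1}(x,q_2)\ge\pi/2-\eta,\qquad
\angle_{q_2}(x,q_1)\ge\pi/2-\eta .
\end{equation}
Our aim is the following proposition.

\begin{Prop}\label{facing}
Suppose $q_1,q_2$ are shallow and satisfy \eqref{thin}. Then the segment
$q_1q_2$ cannot both leave $q_1$ in a page free at $q_1$ and arrive at $q_2$
in a page free at $q_2$.
\end{Prop}

Write $xq_1\cap xq_2=xx'$. Since the angles in \eqref{thin} are positive,
$x'q_1\cup q_1q_2\cup q_2x'$ is a simple closed curve. It is an edge loop in a
suitable subdivision of $X$. By van Kampen's lemma it bounds a reduced disc
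diagram $\phi:T\ra X$ over this subdivision. Thus $T$ is a triangulated disc,
$\phi$ is an isometry on each triangle, and the induced maps of links are
locally injective. We give $T$ the path metric, and use the same names for
points of $\partial T$ and their images. The \emph{base} of $T$ is $q_1q_2$,
its \emph{left side} is $q_1x'$, and its \emph{right side} is $q_2x'$. We
orient $T$ so that it lies to the right as one travels from $q_1$ to $x'$. The
words edge and page always refer to the original cells of $X$.

The next lemma is the finite form of the argument in \cite[Section 3]{X}.

\begin{Le}\label{gb}
$T$ is a $CAT(0)$ disc with flat interior and three geodesic sides. Its angles
at $q_1$ and $q_2$ are less than $\pi$. Its angle at $x'$, plus the sum of the
excesses over $\pi$ of its angles at the boundary points other than the three
corners, is at most $2\eta$.
\end{Le}

\begin{proof}
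Let $\theta(w)$ be the total angle of $T$ at $w$. The link of an interior
point maps to a closed reduced path, so $\theta(w)\ge2\pi$. At a boundary
point which is not a corner, the link maps to a path between two opposite
directions, so $\theta(w)\ge\pi$. Hence $T$ is $CAT(0)$ and its sides are
geodesics. The Gauss--Bonnet formula reads
$$\theta(x')+\theta(q_1)+\theta(q_2)+\sum(\theta(w)-\pi)+\sum(\theta(w)-2\pi)
=\pi,$$
where the first sum is over the other boundary points and the second over the
interior points. By \eqref{thin}, $\theta(q_i)\ge\pi/2-\eta$. So
$\theta(q_i)\le\pi/2+\eta$, and the remaining terms add up to at most
$2\eta<\delta$. For an interior point, $\theta(w)$ is a sum of angles of
triangles of $X$ or a multiple of $\pi$. By (G) it equals $2\pi$.
\end{proof}

We use a developing map $T\ra\mathbb R^2$ to compare directions at different
points. The directions of the left and right sides, oriented toward $x'$, are
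called \emph{forward}. By Lemma \ref{gb} they all lie in an arc of length
$2\eta$. A direction is \emph{upward} if it is within $\eta$ of this arc. Thus
an upward direction is within $3\eta$ of every forward direction, and within
$4\eta$ of every upward direction.

\begin{Le}\label{upward}
Let $wb$ be a nondegenerate straight segment in $T$ with upward direction.
Suppose $b$ lies on the left or right side but not on the base, and that $wb$
either lies in that side or has its interior in the interior of $T$. Then
$\phi(w)\ne x$, and the initial direction of $\phi(wb)$ is within $3\eta$ of
$u_{\phi(w)}$.
\end{Le}

\begin{proof}
By (L1), $\phi(wb)$ is a geodesic of $X$. The lemma is clear if $b=x$, so
assume $b\ne x$. If $b\ne x'$, the link of $T$ at $b$ is an arc of length at
most $\pi+2\eta$. Its subarc from the direction of $bw$ to the forward
direction has length within $3\eta$ of $\pi$. By (L1),
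$\angle_b(\phi(w),x)\ge\pi-3\eta$. If $b=x'$ the same inequality holds, since
the direction of $bw$ is within $2\eta$ of that of $x'q_1$. Hence
$\phi(w)\ne x$, and the bound on the angle sum of the triangle with vertices
$\phi(w),b,x$ gives $\angle_{\phi(w)}(b,x)\le3\eta$.
\end{proof}

\begin{Le}\label{line}
Suppose $q_1$ is shallow and $q_1q_2$ leaves $q_1$ in a free page. Then there
is a geodesic $\sigma$ in $T$ from $q_1$ to the right side which has constant
upward direction, meets the base only at $q_1$, and is mapped by $\phi$ into
the $1$-skeleton of $X$.
\end{Le}

\begin{proof}
The link of $T$ at $q_1$ maps to the shortest path from $u_{q_1}$ to the
direction of $q_1q_2$. The last page of this path is not a trunk, so the path
passes through the edge direction within $\eta$ of $u_{q_1}$. We start
$\sigma$ in the corresponding direction of $T$, which is upward and different
from the direction of the base. We prolong $\sigma$ keeping the angle on its
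right equal to $\pi$. Such a path is a local geodesic of $T$, hence a
geodesic, so it never returns to the base. We claim that it can be prolonged
until it meets the right side, and that the following condition persists:
\begin{itemize}
\item[$(*)$] $\phi\circ\sigma$ runs along an edge $e$ toward an endpoint $v$,
and the part of $T$ adjacent to $\sigma$ on the right is mapped into a page
$S$ that is free for $(e,v)$.
\end{itemize}
Condition $(*)$ holds at the start. Suppose it holds just before a point $w$
of $\sigma$ which is not on the right side. Let $\xi$ be the backward
direction of $\sigma$ at $w$, and follow the link of $w$ from $\xi$ through
the right of $\sigma$. If $w$ is an interior point we can go on for length
$\pi$. If $w$ lies on the left side we can go on until the forward direction,
which is mapped to $u_{\phi(w)}$. The image of this arc is a reduced path
beginning in $S$. As $S$ is not a trunk, Lemma \ref{trunk} shows that its
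length is at least $\pi$. In both cases we obtain an arc $c$ of length $\pi$,
and we prolong $\sigma$ in the direction of its endpoint.

The straight segment in this direction either runs along the left side or
crosses the interior of $T$ to a point of the left or right side. By Lemma
\ref{upward}, $\phi(w)\ne x$ and $\phi(c)$ ends within $3\eta$ of
$u_{\phi(w)}$. This applies at every point of $\sigma$ before the right side,
so $f\circ\phi$ strictly decreases along $\sigma$.

If $\phi(w)$ is interior to $e$, then $(*)$ continues to hold beyond $w$.
Suppose $\phi(w)=v$. Then $\phi(c)$ is a return for $(e,v)$. Since $S$ is not
old, $\phi(c)$ ends at the direction of an edge $e'=vv'$. Let $S'$ be its last
page. Beyond $w$ the path $\phi\circ\sigma$ runs along $e'$ with $S'$ on its
right. If $S'$ were the trunk of $e'$, then $u_v$ would lie in the interior of
the last edge of $\phi(c)$, and $S$ would be the trunk of $e$. So $S'$ is not
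a trunk. This is all that is needed to prolong $\sigma$ along the interior of
$e'$ as above. If $\sigma$ meets the right side by the time it arrives at
$v'$, the lemma is proved. Otherwise $f(v')<f(v)$. Then $S'$ is not old for
$(e',v')$, because $S$ is not old for $(e,v)$, and $(*)$ holds along $e'$.

As $\sigma$ is an injective path in the finite $1$-skeleton of $T$, it reaches
the right side after finitely many steps.
\end{proof}

\noindent
{\bf Proof of Proposition \ref{facing}.}
Suppose both pages are free. Lemma \ref{line} and its mirror image give a path
$\sigma_1$ from $q_1$ to the right side and a path $\sigma_2$ from $q_2$ to
the left side. Since $T$ is a disc, they intersect. Let $w$ be the first point
of $\sigma_1$ on $\sigma_2$. It is not on the base, and the backward
directions of $\sigma_1$ and $\sigma_2$ at $w$ are distinct. Both paths have
upward direction, so these two directions are joined in the link of $w$ by an
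arc of positive length at most $4\eta$. The image of the arc is a reduced path
between directions of edges of $X$. Such a path has length at least
$\delta=10\eta$, a contradiction. \qed

\subsection{Trees in Spheres}

Call $t>0$ \emph{regular} if it is neither the value of $f$ at a vertex nor
the minimum of $f$ on an edge. All but countably many $t$ are regular. For
regular $t$ the sphere $\Sigma_t=f^{-1}(t)$ is a finite graph, made of convex
arcs in the triangles of $X$. Let $q\in\Sigma_t$. If $q$ is interior to a
triangle, $\Sigma_t$ has two germs at $q$. If $q$ is interior to an edge, its
tilt is less than $\pi/2$ and $\Sigma_t$ has one germ in each page. The germs
are tangent to the directions at distance $\pi/2$ from $u_q$.

\begin{Def}
A nonempty compact connected set $A\subset\Sigma_t$, with $t$ regular, is
\emph{straight} if $\angle_q(x,q')\ge\pi/2-\eta$ for all distinct $q,q'\in A$.
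\end{Def}

Denote by $\pi_t$ the nearest point projection onto $\ol B(x,t)$. It moves
points along their geodesics to $x$.

\begin{Le}\label{ball}
If $t$ is regular, $\rho>0$ and $f(p)\ge t+3\rho/\sin\eta$, then
$\pi_t(\ol B(p,\rho))$ is straight.
\end{Le}

\begin{proof}
Let $z,z'\in\ol B(p,\rho)$ have distinct projections $q,q'$. Since
$d(z,z')\le2\rho\le d(q,z)\sin\eta$, we have $\angle_q(z,z')\le\eta$. Since
$\angle_{q'}(q,z')\ge\pi/2$, we have $\angle_q(q',z')\le\pi/2$. The lemma now
follows from $\angle_q(x,z)=\pi$.
\end{proof}

\begin{Le}\label{tree}
A straight set $A$ is a finite tree, and its branch points are shallow. If
$q\in A$ is shallow and $q'\in A-\{q\}$, then the arc in $A$ from $q$ to $q'$
starts in the same page as the segment $qq'$.
\end{Le}

\begin{proof}
For distinct $q,q'\in A$, comparison with an isosceles triangle gives
$\angle_q(x,q')\le\pi/2$. So taking the direction of $qq'$ defines a
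continuous map from $A-\{q\}$ to
$$U_q=\{\xi\in\Link(X,q):\ \pi/2-\eta\le d_q(u_q,\xi)\le\pi/2\}.$$
Suppose $q$ is shallow or interior to a triangle. Then each component of $U_q$
contains the tangent direction of exactly one germ of $\Sigma_t$, and in the
shallow case it lies in the interior of the corresponding page. Hence distinct
germs of $A$ at $q$ lie in distinct components of $A-\{q\}$, and each of these
components is mapped into the component of $U_q$ of its germ. This proves the
last statement. It also shows that $A$ contains no circle, since a circle
would pass through the interior of a triangle. So $A$ is a tree.

Let $q$ be a branch point. It lies on an edge $e$; let $\varphi<\pi/2$ be its
tilt. Two of the germs of $A$ at $q$ lie in pages $S',S''$ that are not
trunks. Near $q$ the union $S'\cup S''$ is flat and convex. The two germs make
the angle $\pi/2-\varphi$ with the direction of $e$ nearest to $u_q$, on
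opposite sides. Take $q',q''$ on these germs at a small distance $a$ from $q$,
and let $m$ be the midpoint of $q'q''$. Then
$$d(q',m)=a\cos\varphi+o(a),\qquad f(m)=t-a\sin\varphi\cos\varphi+o(a).$$
By convexity of $f$ we get $\cos\angle_{q'}(x,q'')\ge\sin\varphi-o(1)$. The
left side is at most $\sin\eta$. Therefore $\varphi\le\eta$.
\end{proof}

\begin{Def}
Let $A$ be straight. The set $\Core(A)$ consists of those $z\in A$ such that,
for every shallow point $q\in A-\{z\}$, the arc in $A$ from $q$ to $z$ starts
in a page that is not free at $q$.
\end{Def}

\begin{Le}\label{core}
$\Core(A)$ is a closed arc or a point.
\end{Le}

\begin{proof}
For each shallow $q\in A$ and each germ of $A$ at $q$ in a free page, let $H$
be the component of $A-\{q\}$ containing this germ. The set $\Core(A)$ is the
intersection of the finitely many closed subtrees $A-H$ (it is $A$ if there
are none). Suppose two of them, $A-H_1$ and $A-H_2$, with base points $q_1$
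and $q_2$, are disjoint. Then $q_2\in H_1$ and $q_1\in H_2$. By Lemma
\ref{tree} this contradicts Proposition \ref{facing}. So the subtrees
intersect pairwise, and by the Helly property of trees $\Core(A)$ is a
nonempty closed subtree. A branch point of $\Core(A)$ would be a shallow point
with three pages that are not free, which Lemma \ref{two} excludes.
\end{proof}

Let $E(A)$ be the set of endpoints of $\Core(A)$, with $E(A)=\Core(A)$ if the
core is a point. Thus $E(A)$ has one or two elements. For trees $A\subset A'$
we denote by $\pr_A:A'\ra A$ the retraction that is constant on the closure of
each component of $A'-A$. These retractions are compatible with further
inclusions of trees.

\begin{Le}\label{ends}
If $A\subset A'$ are straight, then $\pr_A(E(A'))\subset E(A)$.
\end{Le}

\begin{proof}
Let $z'\in E(A')$ and $z=\pr_A(z')$. For $q\in A-\{z\}$ the arcs from $q$ to
$z$ and to $z'$ start in the same germ. Hence $z\in\Core(A)$. Suppose
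$\Core(A)$ is an arc with $z$ in its interior. If $z'\notin A$, then $z$ is a
branch point of $A'$, hence shallow. The two germs of $\Core(A)$ at $z$ and
the germ toward $z'$ lie in three pages that are not free, contrary to Lemma
\ref{two}. If $z'\in A$, then for $q\in A'-A$ all arcs from $q$ to $A$ start
in the same germ as the arc to $z'$. So $\Core(A)\subset\Core(A')$, and $z'=z$
is not an endpoint of $\Core(A')$. This is again a contradiction.
\end{proof}

\subsection{Halving Distances}

We now prove Proposition \ref{halving}. As in the usual proof of property A
for trees, we average along paths toward an end. The new points are that the
tree depends on the starting point and that the paths may be short. Both are
handled by choosing radii at random.

Set $M=5N^2$ and $s=3Mr/\sin\eta$. Choose $t_0\in\mathbb R$ such that all
positive numbers $t_j=t_0+jr$ ($j\in\mathbb Z$) are regular. Let $i,m,n,l$ be
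independent and uniformly distributed integers with
$$0\le i<N,\qquad 2\le m\le N^2+1,\qquad N^2+3\le n\le N^2+N+2,\qquad
1\le l\le N.$$
Given $p\in X$, let $t=t(p)$ be the largest $t_j$ with $j\equiv i$ mod $N$ and
$t_j\le f(p)-s$. If $t\le0$, set $g(p)=x$. Otherwise write
$$\bar p=\pi_t(p),\qquad A_p(j)=\pi_t(\ol B(p,jr))\quad(1\le j\le M).$$
By Lemma \ref{ball} these sets form an increasing sequence of straight trees.
Choose $z$ uniformly in $E(A_p(n))$, independently of $m$ and $l$. Travel from
$\bar p$ along the arc in $A_p(m)$ to $\pr_{A_p(m)}(z)$. Stop after length
$lr/4$, or at the end of the arc if that comes first, and call the resulting
point $g(p)$.

Let $\kappa_p$ be the law of $g(p)$. It has finite support, and
$d(p,g(p))\le s+2Nr$. This gives part (i) of Proposition \ref{halving}. Part
(ii) is the next lemma.

\begin{Le}\label{couple}
If $d(p,p')\le r$, then $g(p)$ and $g(p')$ can be coupled so that
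$d(g(p),g(p'))\le r/2$ with probability at least $1-23/N$.
\end{Le}

\begin{proof}
We use the same $i,m,n$ for both points. Since $|f(p)-f(p')|\le r$, we have
$t(p)=t(p')$ for all but at most one value of $i$. Fix such an $i$. If the
common value $t$ is not positive then $g(p)=g(p')$, so assume $t>0$. Note that
$$A_p(j-1)\subset A_{p'}(j)\subset A_p(j+1)\qquad(2\le j<M).$$

\emph{The choice of $n$.} Let $A=A_p(N^2+2)$. It contains $A_p(m)$ and
$A_{p'}(m)$, and is contained in $A_p(n-1)$. By Lemma \ref{ends} the sets
$E_j=\pr_A(E(A_p(j)))$, $j\ge N^2+2$, decrease with $j$, and
$$E_{n+1}\subset\pr_A(E(A_{p'}(n)))\subset E_{n-1}.$$
Each $E_j$ has one or two elements. So $E_{n+1}=E_{n-1}$ for all but at most
two values of $n$. Fix such an $n$. A map defined on a set with at most two
elements sends the uniform measure to the uniform measure on its image. We can
therefore couple the endpoints $z,z'$ chosen for $p,p'$ so that they have the
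same projection $w\in A$. Fix $w$.

\emph{The choice of $m$.} The path $\pi_t(pp')$ has length at most $r$ and
lies in $A_p(1)\cap A_{p'}(1)$. So the same is true of the arc from $\bar p$
to $\bar p'$. Let $y$ be the point of this arc where the arcs from $\bar p$
and from $\bar p'$ to $w$ merge. Denote by $a,a'\le r$ the lengths of the arcs
from $\bar p,\bar p'$ to $y$, and by $I$ the arc from $y$ to $w$. Both
$I\cap A_p(j)$ and $I\cap A_{p'}(j)$ are initial subarcs of $I$. Set
$$h(j)=\min\{Nr,\ \mathrm{length}(I\cap A_p(j))\},\qquad
h'(j)=\min\{Nr,\ \mathrm{length}(I\cap A_{p'}(j))\}.$$
Both $h(m)$ and $h'(m)$ lie between $h(m-1)$ and $h(m+1)$. The sum of
$h(m+1)-h(m-1)$ over all $m$ is at most $2Nr$. Hence $|h(m)-h'(m)|\le r/4$ for
all but at most $8N$ of the $N^2$ values of $m$. Fix such an $m$. The points
$\pr_{A_p(m)}(z)$ and $\pr_{A_{p'}(m)}(z')$ are the far ends of $I\cap A_p(m)$
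and $I\cap A_{p'}(m)$.

\emph{The choice of $l$.} Pick an integer $c$ with $|c|\le4$ and
$|cr/4-(a'-a)|\le r/4$. We use $l$ for $p$, and $l'\equiv l+c$ mod $N$ for
$p'$. Suppose $9\le l\le N-4$, which excludes $12$ values. Then $l'=l+c$ and
$l,l'\ge5$. So $g(p)$ and $g(p')$ lie on $I$, at arc lengths
$$\min\{lr/4-a,\ h(m)\}\qquad\text{and}\qquad\min\{l'r/4-a',\ h'(m)\}$$
from $y$. These two numbers differ by at most $r/4$.

The excluded choices have total probability at most $(1+2+8+12)/N$.
\end{proof}

With Lemma \ref{couple}, Proposition \ref{halving} and Theorem \ref{thA} are
proved.

\section{Rapid Decay}\label{secB}

An isometric action of a group $\Gamma$ on a metric space $X$ is
\emph{uniformly discrete} if there are $r_0>0$ and $N_0$ such that
\begin{equation}\label{discrete}
\#\{\gamma\in\Gamma: d(p,\gamma p)\le r_0\}\le N_0\qquad\text{for all }p\in X.
\end{equation}
In this section we prove the following criterion and then apply it to
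$2$-complexes.

\begin{Th}\label{thB}
Let $X$ be a complete $CAT(0)$ space with linear property A, $o\in X$, and
$\Gamma$ a group with a uniformly discrete isometric action on $X$. Then
$\Gamma$ has property RD with respect to $\ell(\gamma)=d(o,\gamma o)$.
\end{Th}

Until the end of its proof, $X$ and $\Gamma$ are as in the theorem, and
$C\ge1$ is the constant of Definition \ref{linA} for $\epsilon=1/2$.

\subsection{Kernels}

We need a class of operators somewhat larger than convolutions. Let $Z$ be a
free $\Gamma$-set with finitely many orbits, equipped with an equivariant map
$\tau:Z\ra X$. A \emph{kernel} on $Z$ is a $\Gamma$-invariant function
$F:Z\times Z\ra[0,\infty)$ supported on finitely many orbits. It has
\emph{range at most $r$} if $F(z,z')\ne0$ implies $d(\tau z,\tau z')\le r$.
Let $\|F\|$ be its norm as an operator on $\ell^2(Z)$, and set
$$|F|^2=\sum_{z\in Z_0}\sum_{z'\in Z}F(z,z')^2,$$
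where $Z_0$ is a set of representatives of the orbits. This is the sum of
$F^2$ over the orbits in $Z\times Z$, so it is unchanged by transposition. For
symmetric $F$ we have $|F|^2=\sum_{z\in Z_0}\|F\mathbf 1_{\{z\}}\|^2$, and
therefore
\begin{equation}\label{power}
|F^k|\le\|F\|^{k-1}|F|.
\end{equation}
Define $K(r)\in[0,\infty]$ as the supremum of $\|F\|/|F|$ over all $(Z,\tau)$
and all nonzero kernels of range at most $r$. Restricting to symmetric kernels
lowers this supremum by a factor of at most $2$, as one sees by adding to $F$
its transpose.

The first lemma is an instance of operator norm localization (X. Chen,
R. Tessera, X. Wang and G. Yu \cite{CTWY}).

\begin{Le}\label{local}
Let $F$ be a symmetric kernel of range at most $r$ with $\|F\|=1$. Then there
are a finite set $V\subset Z$ with $\tau(V)$ contained in a closed ball of
radius $Cr$, a number $\rho\ge1/4$, and a positive unit vector
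$g\in\ell^2(V)$, such that
$$\sum_{z'\in V}F(z,z')g(z')=\rho\, g(z)\qquad\text{for all } z\in V.$$
\end{Le}

\begin{proof}
Choose a finitely supported unit vector $h\ge0$ with
$\langle Fh,h\rangle\ge1/2$. Apply Definition \ref{linA} to $\tau(\supp h)$ at
scale $r$, and put $h_c(z)=h(z)\sqrt{\mu_{\tau z}(c)}$ for $c\in X$. Then
$\sum_c\|h_c\|^2=1$, and $\sum_c\langle Fh_c,h_c\rangle\ge1/4$ by
\eqref{affinity}. So some nonzero $h_c$ satisfies
$\langle Fh_c,h_c\rangle\ge\|h_c\|^2/4$. Its support is mapped into
$\ol B(c,Cr)$. The restriction of $F$ to this support is a symmetric
nonnegative matrix with largest eigenvalue $\rho\ge1/4$. Let $g$ be a
nonnegative unit eigenvector for $\rho$, and $V$ its support.
\end{proof}

\begin{Le}\label{base}
$K(r_0/2C)\le8\sqrt{N_0}$.
\end{Le}

\begin{proof}
Let $F$ and $V$ be as in Lemma \ref{local}, with $r=r_0/2C$. By
\eqref{discrete} each orbit has at most $N_0$ points in $V$. Hence
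$1/16\le\rho^2\le\sum_{z,z'\in V}F(z,z')^2\le N_0|F|^2$.
\end{proof}

\subsection{Barycenters of Paths}\label{bary}

Let $F,r,V,\rho,g$ be as in Lemma \ref{local}, and extend $g$ by zero to $Z$.
Set
$$r'=r/4C,\qquad J=\lceil256C^4\rceil .$$
A \emph{$k$-path} is a sequence $\omega=(z_0,\dots,z_k)$ in $Z$ whose weight
$F(\omega)=\prod_{j=1}^kF(z_{j-1},z_j)$ is positive. Its barycenter
$b(\omega)$ is the barycenter of the average of the Dirac measures at
$\tau z_1,\dots,\tau z_k$. The map $b$ is $\Gamma$-equivariant.

The following lemma says that, for a suitable bounded $k$, the barycenter of a
path can often be predicted from either one of its endpoints.

\begin{Le}\label{predict}
There are an integer $1\le k\le2^J$ and maps $a,a':V\ra X$ such that
$$\sum_{\omega\in\Omega}g(z_0)F(\omega)g(z_k)\ge\tfrac12\,4^{-k},$$
where $\Omega$ is the set of $k$-paths $\omega=(z_0,\dots,z_k)$ in $V$ with
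$d(a(z_0),b(\omega))\le r'$ and $d(a'(z_k),b(\omega))\le r'$.
\end{Le}

\begin{proof}
Let $(z_j)_{j\in\mathbb Z}$ be the stationary Markov chain on $V$ with
distribution $g^2$ and transition probabilities $F(z,z')g(z')/\rho g(z)$. The
probability of a $k$-path $\omega$ in $V$ is $\rho^{-k}g(z_0)F(\omega)g(z_k)$.
For $k\ge1$ and $j\in\mathbb Z$, let $\alpha^k_j$ be the average of the Dirac
measures at $\tau z_{jk+1},\dots,\tau z_{jk+k}$, and let $b^k_j$ be its
barycenter. The number $v(k)=\E\Var(\alpha^k_j)$ does not depend on $j$, and
$0\le v(k)\le C^2r^2$.

We have $\alpha^{2k}_0=(\alpha^k_0+\alpha^k_1)/2$. Applying \eqref{variance}
to $\alpha^k_0$ and $\alpha^k_1$ at the point $y=b^{2k}_0$ gives
$$v(2k)\ge v(k)+\tfrac12\E\big[d(y,b^k_0)^2+d(y,b^k_1)^2\big]
\ge v(k)+\tfrac14\E\, d(b^k_0,b^k_1)^2 .$$
Add these inequalities for $k=1,2,4,\dots,2^{J-1}$. For one of these values of
$k$, which we fix, we obtain
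$$\E\, d(b^k_{-1},b^k_0)^2=\E\, d(b^k_0,b^k_1)^2\le4C^2r^2/J\le r'^2/4 .$$

Given $z_0$, the points $b^k_{-1}$ and $b^k_0$ are independent. For $z\in V$
let $a(z)$ be the barycenter of the conditional law of $b^k_0$ given $z_0=z$.
Since barycenters minimize the mean square distance,
$\E\, d(a(z_0),b^k_0)^2\le r'^2/4$. Similarly $b^k_0$ and $b^k_1$ are
independent given $z_k$, and we find $a'$ with
$\E\, d(a'(z_k),b^k_0)^2\le r'^2/4$. By Chebyshev's inequality the path
$(z_0,\dots,z_k)$ lies in $\Omega$ with probability at least $1/2$. The lemma
follows since $\rho\ge1/4$.
\end{proof}

\subsection{Halving the Range}

The barycenter of a path now serves as an approximate version of the centroids
used in \cite{CR} and by M. Sapir \cite{Sa}. An exact centroid would give
property RD at once. An approximate one gives a kernel of smaller range.

\begin{Prop}\label{double}
There is a constant $L$, depending only on $C$, such that $K(r)\le L\,K(r/2)$
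for all $r>0$.
\end{Prop}

\begin{proof}
Let $F$ be a symmetric kernel of range at most $r$ with $\|F\|=1$. We keep the
notation of Section \ref{bary} and Lemma \ref{predict}. Consider the pairs
$(z,b(\omega))\in Z\times X$, where $\omega$ is any $k$-path in $Z$ that
starts or ends at $z$, together with the $\Gamma$-translates of the pairs
$(z,a(z))$ and $(z,a'(z))$, $z\in V$. They form finitely many orbits. So the
set $W$ of those $p$ for which $(z,p)$ is such a pair for some $z\in Z_0$ is
finite. Let $\mu_p$ ($p\in W$) be given by Definition \ref{linA} at scale
$r'$. For each of our pairs $(z,p)$, take the unique $\gamma$ with
$z\in\gamma Z_0$ and set
$$\nu_{z,p}=\gamma_*\mu_{\gamma^{-1}p}.$$
This family of measures is equivariant. We have
$\supp\nu_{z,p}\subset\ol B(p,r/4)$, and $\ov(\nu_{z,p},\nu_{z,p'})\ge1/2$
when $d(p,p')\le r'$.

Let $Z'$ be the set of all $(z,c)\in Z\times X$ with $c\in\supp\nu_{z,p}$ for
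some $p$, and let $\tau'(z,c)=c$. Then $Z'$ is a free $\Gamma$-set with
finitely many orbits. Define a kernel on $Z'$ by
$$G\big((z,c),(z',c')\big)=\sum_\omega F(\omega)
\sqrt{\nu_{z,b(\omega)}(c)\,\nu_{z',b(\omega)}(c')},$$
where the sum is over all $k$-paths in $Z$ from $z$ to $z'$. In a nonzero term
both $c$ and $c'$ are within $r/4$ of $b(\omega)$. So $G$ has range at most
$r/2$.

For fixed $z,z',\omega$, the square root is a unit vector in the variable
$(c,c')$. The triangle inequality gives
$$\sum_{c,c'}G\big((z,c),(z',c')\big)^2\le\Big(\sum_\omega F(\omega)\Big)^2
=F^k(z,z')^2 .$$
Together with \eqref{power} this yields $|G|\le|F^k|\le|F|$.

To bound $\|G\|$ from below, define unit vectors $h,h'\in\ell^2(Z')$, which
vanish unless $z\in V$, by
$$h(z,c)=g(z)\sqrt{\nu_{z,a(z)}(c)},\qquad
h'(z,c)=g(z)\sqrt{\nu_{z,a'(z)}(c)}.$$
Then $\langle h,Gh'\rangle$ is the sum, over the $k$-paths
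$\omega=(z_0,\dots,z_k)$ with endpoints in $V$, of
$$g(z_0)F(\omega)g(z_k)\,
\sum_c\sqrt{\nu_{z_0,a(z_0)}(c)\,\nu_{z_0,b(\omega)}(c)}\,
\sum_{c'}\sqrt{\nu_{z_k,a'(z_k)}(c')\,\nu_{z_k,b(\omega)}(c')}.$$
For $\omega\in\Omega$ each of the two inner sums is at least $1/2$, by
\eqref{affinity}. Lemma \ref{predict} now shows that
$$\tfrac18\,4^{-k}\le\|G\|\le K(r/2)\,|G|\le K(r/2)\,|F| .$$
Hence $\|F\|/|F|\le8\cdot4^kK(r/2)$. Allowing a factor $2$ for symmetrization,
we may take $L=16\cdot4^{2^J}$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{thB}.}
The function $K$ is nondecreasing. By Lemma \ref{base} and Proposition
\ref{double} there is a constant $C'$ with $K(r)\le C'(1+r)^D$, where
$D=\log_2L$. Let $\psi$ be a finitely supported function on $\Gamma$ vanishing
outside $\{\ell\le r\}$. Replacing $\psi$ by its absolute value does not
decrease $\|\lambda(\psi)\|$, so we may assume $\psi\ge0$. Take $Z=\Gamma$,
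$\tau(\gamma)=\gamma o$ and $F(\gamma,\gamma')=\psi(\gamma^{-1}\gamma')$. This
kernel has range at most $r$, and $|F|=\|\psi\|_2$. It is the operator of
$\psi$ in the right regular representation, so $\|F\|=\|\lambda(\psi)\|$. Thus
$\|\lambda(\psi)\|\le C'(1+r)^D\|\psi\|_2$. \qed

\subsection{Groups Acting on $2$-Complexes}

\begin{Th}\label{main}
Let $X$ be a product of finitely many $CAT(0)$ $2$-complexes, $o\in X$, and
$\Gamma$ a group acting on $X$ by isometries. Suppose that either the action
is proper and cocompact, or the action is cellular and the vertex stabilizers
have uniformly bounded order. Then $\Gamma$ has property RD with respect to
$\ell(\gamma)=d(o,\gamma o)$.
\end{Th}

\begin{proof}
The space $X$ is complete and $CAT(0)$, and it has linear property A by
Theorem \ref{thA}. In view of Theorem \ref{thB} it remains to check
\eqref{discrete}. This is clear for a proper cocompact action.

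In the second case, let $m$ be the number of factors and $B$ a bound for the
orders of the vertex stabilizers. For $p\in X$ the product of the barycentric
coordinates in the factors is a probability measure whose support is the
vertex set $V_p$ of the smallest cell containing $p$. It is a Lipschitz
function of $p$ for the $\ell^1$ norm. So there is $r_0>0$ such that
$V_p\cap V_{p'}\ne\emptyset$ whenever $d(p,p')\le r_0$. If
$d(p,\gamma p)\le r_0$, then $\gamma$ sends some element of $V_p$ into $V_p$.
As $V_p$ has at most $3^m$ elements, \eqref{discrete} holds with $N_0=9^mB$.
\end{proof}

Applying the theorem to universal covers we obtain the following.

\begin{Cor}\label{compact}
The fundamental group of a compact connected nonpositively curved piecewise
Euclidean $2$-complex has property RD.
\end{Cor}

\noindent
\emph{Remark.} The exponent $D$ given by the proof is very large, but it
depends only on the number of factors and on the constants $\delta$ in (G).
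The assumption on the dimension is needed only for Theorem \ref{thA}. We do
not know whether every cocompact $CAT(0)$ space has linear property A, and the
problem for general $CAT(0)$ groups is not settled here.

\end{document}
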